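# The Onsager exponent of steady planar Euler flows without stagnation points is 7 − 4√3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha_*=7-4\sqrt3=0.0717\ldots$. We prove that every $C^\alpha$ weak solution of the steady planar Euler equations with $\alpha>\alpha_*$ satisfies Bernoulli's law away from its stagnation points. We also construct $C^{\alpha_*}$ solutions without stagnation points that violate Bernoulli's law in every open set. The same number is the exact Hölder threshold for the Liouville theorem of Hamel and Nadirashvili.

## 1. Introduction

Let $0<\alpha<1$ and let $\Omega\subset\mathbb R^2$ be open. A *$C^\alpha$ flow* is a field $u\in C^\alpha_{\rm loc}(\Omega;\mathbb R^2)$ such that, for some $p$,
$$\operatorname{div}u=0,\qquad \operatorname{div}(u\otimes u+pI)=0$$
in distributions. Schauder estimates give $p\in C^\alpha_{\rm loc}$. Zeros of $u$ are called stagnation points. Local conservation of energy is *Bernoulli's law*:
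$$\operatorname{div}(Bu)=0,\qquad B=p+\tfrac12|u|^2 .$$
The steady Onsager problem asks for which $\alpha$ this law must hold.

### Previous results

*Conservation.* Bernoulli's law holds for $\alpha>1/3$ by Constantin–E–Titi [3] and Duchon–Robert [6]. For time-dependent flows the exponent $1/3$ is sharp, by Isett [12] and, in the plane, Giri–Radu [9]. Shvydkoy [16] raised the steady planar problem, and Luo–Shvydkoy [14] studied the absence of anomalous dissipation for homogeneous solutions.

*Flexibility.* Choffrut–Székelyhidi [2] proved an h-principle for steady flows in $L^\infty$. They pointed out the Hölder problem, and explained why the time-dependent constructions do not apply to it. Enciso–Peñafiel-Tomás–Peralta-Salas [7] obtained steady flows of class $C^\alpha$, for some small $\alpha>0$, in three dimensions. I know of no earlier continuous steady planar flow that violates Bernoulli's law.

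*Liouville theorems.* Hamel–Nadirashvili [11] proved that a $C^2$ flow in $\mathbb R^2$ with
$$0<\inf|u|\le\sup|u|<\infty\tag{1}$$
is a shear flow. Gui–Li–Xie–Xu [10] recently lowered the regularity to $H^1_{\rm loc}$, and noted the discontinuous counterexample $x^\perp/|x|$. When the pressure is constant, Tione [17] needs only $u\in L^3_{\rm loc}$.

### New results

We write $(y_1,y_2)^\perp=(-y_2,y_1)$. Locally $u=(\partial_2\psi,-\partial_1\psi)$, and $u=|u|(\cos\theta,\sin\theta)$ where $u\ne0$.

**Theorem 1 (rigidity).** *Let $u$ be a $C^\alpha$ flow.*

*(a) If $\alpha>\alpha_*$, Bernoulli's law holds in $\{u\neq0\}$. It holds in all of $\Omega$ if, in addition, the critical values of the local stream functions $\psi$ have measure zero.*

*(b) For any $\alpha>0$, if $u$ has no zeros and satisfies Bernoulli's law, then $p,\theta\in C^{1,\alpha}_{\rm loc}$ and $\nabla p=-|u|^2\nabla^\perp\theta$. If moreover $\Omega=\mathbb R^2$ and (1) holds, then $u$ is a shear flow.*

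**Theorem 2 (flexibility, including the endpoint).** *Let $\bar u$ be a smooth flow without zeros in a simply connected open set, and let $\Omega$ be an open set compactly contained in it. For every $\varepsilon>0$ there is a flow $u\in C^{\alpha_*}(\overline\Omega)$ without zeros, with $\|u-\bar u\|_\infty<\varepsilon$, that violates Bernoulli's law in every nonempty open subset of $\Omega$.*

*If $\bar u$ is a nonzero constant, the same holds with $\Omega=\mathbb R^2$ and $u$ doubly periodic.*

Shear flows satisfy Bernoulli's law, so the two theorems give a complete dichotomy.

**Corollary.** *For $0<\alpha<1$ the following are equivalent:*

1. *$\alpha>7-4\sqrt3$.*
2. *Every $C^\alpha$ flow without stagnation points satisfies Bernoulli's law.*
3. *Every $C^\alpha$ flow in $\mathbb R^2$ satisfying (1) is a shear flow.*

For flows with arbitrary stagnation sets, the threshold for Bernoulli's law therefore lies in $[\alpha_*,1/3]$. We do not determine it.

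### Method

Our argument has a parallel in Tione's idea for the pressureless system [17], which builds on [1]. There the speed is constant on the level curves of $\psi$, so a chain rule removes it from the equation. What remains is a rigid problem for the direction of the flow.

With a pressure, transport along the level curves is exactly what is in doubt. In Section 2 we measure its failure on thin stream tubes and prove a quantitative chain rule. This yields an approximate elliptic system for direction and pressure, which in turn improves the transport estimate. The improvement never stalls precisely when $16\alpha>(1+\alpha)^2$, that is, when $\alpha>\alpha_*$.

One step in Section 3 resembles this renormalization in reverse. Multiplying $u$ by a rapidly oscillating function of $\psi$ removes one component of the Reynolds stress. An oblique wave removes the other.

## 2. Rigidity

### 2.1. Streamline coordinates

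Near a point where $u\ne0$, rotate so that $u_1>0$. The von Mises variables $X=(x,z)=(x_1,\psi)$ are $C^{1,\alpha}$ coordinates, ranging over an open set $O$. Put
$$q=u_1,\qquad v=1/q,\qquad w=u_2/u_1,\qquad n=1+w^2 .$$
The forms
$$\begin{aligned}dx_2&=w\,dx+v\,dz,\\ u_1u_2\,dx_2-(u_2^2+p)\,dx_1&=-p\,dx+qw\,dz,\\ (u_1^2+p)\,dx_2-u_1u_2\,dx_1&=pw\,dx+(q+pv)\,dz\end{aligned}$$
are locally differentials of $C^1$ functions. Hence
$$v_x=w_z,\qquad (qw)_x=-p_z,\qquad (q+pv)_x=(pw)_z,\tag{2}$$
both in distributions and integrated over rectangles. Likewise, Bernoulli's law says that $B\,dz$ is closed, that is, $B_x=0$.

A subscript $0$ on $p,q,v,w,n$ denotes the value at a reference point $X_0$. Define the function
$$E=q+(p-p_0)v+w_0qw=n_0q+v(p-p_0)+w_0q(w-w_0).\tag{3}$$
By (2), its flux is quadratic and involves only $p$ and $w$:
$$E_x=\big((p-p_0)(w-w_0)\big)_z .\tag{4}$$

Consider a rectangle $\mathcal R=[x,x+h]\times I$ with $|I|=\ell$. Write $\delta f(z)=f(x+h,z)-f(x,z)$, and let $\langle\cdot\rangle_I$ be the mean over $I$. Taking $X_0$ to be the lower left corner, set
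$$D(\mathcal R)=\int_I\delta E\,dz .$$

All estimates in this section concern sufficiently small rectangles in an arbitrary compact subset of $O$. Constants may depend on that subset, the flow and the exponents. We consider two properties:
$$\mathbf P(\beta):\ \ p,w\in C^\beta_{\rm loc}(O);\qquad\qquad \mathbf T(\tau):\ \ |D(\mathcal R)|\lesssim h\,\ell^\tau .$$
Property $\mathbf P(\alpha)$ holds by assumption, and $\mathbf T(\alpha)$ follows from (4). Under $\mathbf P(\beta)$, (4) also gives
$$|D(\mathcal R)|\lesssim h\max(h,\ell)^{2\beta}.\tag{5}$$

In the next three lemmas $\alpha\le\tau<1-\alpha$, and
$$G(\tau)=\frac{2\alpha}{1+\alpha-\tau}\in[2\alpha,1).$$

### 2.2. A quantitative chain rule

**Lemma 3.** *Assume $\mathbf T(\tau)$ and $\mathbf P(\beta)$, with $\alpha\le\beta<1$. Let $h,\ell\le r$, and let $v_*$ be the value of $v$ at a point within distance $O(r)$ of $\mathcal R$. Then*
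$$|\langle\delta q\rangle_I|+|\langle\delta(qw)\rangle_I|\lesssim r^\beta+r\ell^{\tau-1},\tag{6}$$
$$|\langle\delta v\rangle_I+v_*^2\langle\delta q\rangle_I|\lesssim r^\alpha|\langle\delta q\rangle_I|+r^{\alpha+\beta}+r^{G(\tau)}.\tag{7}$$

*Proof.* By (3),
$$n_0\langle\delta q\rangle_I=D(\mathcal R)/\ell+O(r^\beta).\tag{8}$$
Also $\delta(qw)=w_0\,\delta q+O(r^\beta)$. This proves (6).

Next, $\delta v=-fg$, where $f(z)=v(x,z)v(x+h,z)$ and $g=\delta q$. Both factors are bounded in $C^\alpha(I)$. Let $f_j,g_j$ be their piecewise constant averages on the dyadic subintervals of $I$ of length $\ell_j=2^{-j}\ell$. Orthogonality of martingale differences gives
$$\langle fg\rangle_I-\langle f\rangle_I\langle g\rangle_I=\sum_{j\ge0}\big\langle(f_{j+1}-f_j)(g_{j+1}-g_j)\big\rangle_I .$$
We have $|f_{j+1}-f_j|\lesssim\ell_j^\alpha$. Applying (6) on the subintervals also gives
$$|g_{j+1}-g_j|\lesssim\min\big(\ell_j^\alpha,\ r^\beta+r\ell_j^{\tau-1}\big).$$
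So the sum is bounded by a constant times
$$r^{\alpha+\beta}+\sum_j\min\big(\ell_j^{2\alpha},\ r\ell_j^{\alpha+\tau-1}\big).$$
Since $\alpha+\tau<1$, the last series decays geometrically on both sides of the scale $r^{1/(1+\alpha-\tau)}$. It is therefore $O(r^{G(\tau)})$. Finally, $\langle f\rangle_I=v_*^2+O(r^\alpha)$. ∎

### 2.3. Transport improves direction and pressure

**Lemma 4.** *$\mathbf T(\tau)$ implies $\mathbf P(G(\tau))$.*

*Proof.* It suffices to show that $\mathbf P(\beta)$, with $\alpha\le\beta<G(\tau)$, implies $\mathbf P(\beta')$ for $\beta'=\min(\alpha+\beta,G(\tau))$. Finitely many applications then prove the lemma.

Work in a square of side $C_0r$ centered at $X_0$, where $C_0$ is a large fixed constant. For distributions on this square, write $F\approx F'$ if
$$F-F'=\partial_xe_1+\partial_ze_2+r\,\partial_x\partial_ze_3,\qquad \|e_i\|_\infty\lesssim r^{\beta'} .$$
Freezing the factors $v,q$ that multiply $p-p_0$ and $w-w_0$ costs $O(r^{\alpha+\beta})$. The flux in (4) is $O(r^{2\beta})$. Thus (2)–(4) give
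$$n_0q_x+v_0p_x+w_0q_0w_x\approx0,\qquad -p_z\approx w_0q_x+q_0w_x .$$

For every rectangle in the square, (5) and (8) give $|\int_I\delta q|\lesssim r^{1+\beta}$. Then (7) gives $|\int_I\delta(v+v_0^2q)|\lesssim r^{1+\beta'}$. Regard this last integral as a function of the upper right corner of the rectangle. Its mixed derivative is $(v+v_0^2q)_x$, so
$$w_z=v_x\approx-v_0^2q_x .$$
Eliminating $q_x$ and setting $Z=\partial_z-(v_0w_0/n_0)\partial_x$, we obtain
$$Zw\approx\frac{v_0^3}{n_0}\,p_x,\qquad Zp\approx-\frac{q_0}{n_0}\,w_x .\tag{9}$$

Let $\mathcal L=Z^2+(v_0/n_0)^2\partial_x^2$. By (9), $\mathcal Lp$ and $\mathcal Lw$ are sums of first derivatives of distributions that are $\approx0$. Moreover, $r^2\mathcal L=\Delta_\zeta$ in the coordinates
$$X=X_0+rM_{X_0}\zeta,\qquad M_X=\begin{pmatrix}v/n&-vw/n\\0&1\end{pmatrix}(X).$$

Let $\chi$ be a radial mollifier supported in the unit disc, and define
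$$p^r(X)=\int p(X+rM_X\zeta)\,\chi(\zeta)\,d\zeta .$$
The function $\chi-4\chi(2\,\cdot)$ is radial with mean zero. It therefore equals $\Delta\phi$ for a smooth $\phi$ supported in the unit disc. Testing $\mathcal Lp$ against $\phi(\zeta)$ gives $|p^r(X_0)-p^{r/2}(X_0)|\lesssim r^{\beta'}$. Since $X_0$ is arbitrary, dyadic summation gives
$$|p^r-p|\lesssim r^{\beta'} .$$

Suppose $|X-X_0|\le\epsilon r$ with $\epsilon\le1$. The kernels defining $p^r(X)$ and $p^r(X_0)$ both have integral one, and they differ by $O(\epsilon+r^\alpha)$ in $L^1$. So the oscillation $o(\rho)$ of $p$ on the disc of radius $\rho$ about $X_0$ satisfies
$$o(\epsilon r)\le C(\epsilon+r^\alpha)\,o(C_0r)+Cr^{\beta'} .$$
As $\beta'<1$, we can fix $\epsilon$ with $2C\epsilon<(\epsilon/C_0)^{\beta'}$. Iterating over scales with $r^\alpha\le\epsilon$ gives $o(\rho)\lesssim\rho^{\beta'}$. The same argument applies to $w$. ∎

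### 2.4. Direction and pressure improve transport

We use the bisection argument of Young integration [18]. Cut a rectangle $\mathcal R$ of width $k$ into left and right halves $\mathcal R_-,\mathcal R_+$. Only $\mathcal R_+$ has a new reference point. The first expression in (3) shows that, under $\mathbf P(\beta)$,
$$|D(\mathcal R)-D(\mathcal R_-)-D(\mathcal R_+)|\lesssim \ell k^\beta\big(|\langle\delta v\rangle_I|+|\langle\delta(qw)\rangle_I|\big),\tag{10}$$
where $\delta$ is taken across $\mathcal R_+$.

**Lemma 5.** *Assume $\mathbf T(\tau)$. Let $\alpha\le\beta\le G(\tau)$ and $\beta<1/2$. Then $\mathbf T(\tau')$ holds for*
$$\tau'=\min\Big(2\beta,\ \frac{\tau+\beta}{1+\beta}\Big).$$

*Proof.* Lemma 4 gives $\mathbf P(\beta)$. If $h\le2\ell$, use (5). Otherwise bisect until the widths lie in $(\ell,2\ell]$. By (5), the final pieces contribute $O(h\ell^{2\beta})$ in total.

By (10), Lemma 3 and $\beta\le G(\tau)$, cutting a piece of width $k$ costs $O(\ell k^{2\beta}+k^{1+\beta}\ell^\tau)$. There are $h/k$ such pieces. Summing over dyadic $k\in(2\ell,h]$ and using $2\beta<1$, we get
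$$|D(\mathcal R)|\lesssim h\ell^{2\beta}+h^{1+\beta}\ell^\tau .$$
Trivially also $|D(\mathcal R)|\lesssim\ell$. The lemma follows from
$$\min(\ell,\ h^{1+\beta}\ell^\tau)\le\ell^{\frac\beta{1+\beta}}\,(h^{1+\beta}\ell^\tau)^{\frac1{1+\beta}}=h\,\ell^{\frac{\tau+\beta}{1+\beta}} .\qquad∎$$

### 2.5. Proof of Theorem 1(a)

We may assume $\alpha_*<\alpha\le1/4$. The roots of $\alpha^2-14\alpha+1$ are $7\pm4\sqrt3$, so
$$c_\alpha:=4\alpha-\tfrac14(1+\alpha)^2>0 .$$
For $\alpha\le\tau<1-\alpha$ it follows that
$$2G(\tau)-\tau=\frac{4\alpha-\tau(1+\alpha-\tau)}{1+\alpha-\tau}\ge c_\alpha .$$
Apply Lemma 5 with $\beta=\min(G(\tau),\frac12-\frac\alpha4)$. It increases $\tau$ by at least $\min(c_\alpha,\alpha^2/2)$. Starting from $\mathbf T(\alpha)$, finitely many steps give $\mathbf T(\tau)$ for every $\tau<1-\alpha$. By Lemma 4, $\mathbf P(\beta)$ holds for every $\beta<1$.

Fix $\beta\in(1-\alpha,1)$ and bisect a rectangle until the widths are at most $\ell$. Since $v,qw\in C^\alpha$, each cut in (10) costs $O(\ell k^{\alpha+\beta})$. As $\alpha+\beta>1$, summation and (5) give
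$$|D(\mathcal R)|\lesssim h\ell^{2\beta}+\ell h^{\alpha+\beta}.$$
Divide by $\ell$ and let $\ell\to0$, using $2\beta>1$. By (3), on every streamline,
$$n_0\,\delta q+v_0\,\delta p+w_0q_0\,\delta w=O(h^{\alpha+\beta}).$$
In particular $\delta q=O(h^\beta)$. Taylor expansion of $B=p+\frac12(1+w^2)q^2$ now gives
$$\delta B=q_0\big(n_0\,\delta q+v_0\,\delta p+w_0q_0\,\delta w\big)+O(h^{2\beta})=o(h).$$
Hence $B_x=0$, which is Bernoulli's law in $\{u\ne0\}$.

For the second assertion we use a level-set cutoff as in [17]. Let $\zeta$ be a test function supported in a disc in $\Omega$. The set $F=\psi(\{u=0\}\cap\operatorname{supp}\zeta)$ is compact and null. Choose smooth $f_k:\mathbb R\to[0,1]$ that vanish near $F$ and tend to $1$ off $F$. Then $\zeta f_k(\psi)\in C^1_c(\{u\neq0\})$. Since $u\cdot\nabla\psi=0$,
$$\int f_k(\psi)\,Bu\cdot\nabla\zeta=0 .$$
By the coarea formula, $u=0$ almost everywhere on $\psi^{-1}(F)$. Letting $k\to\infty$ completes the proof. ∎

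### 2.6. Proof of Theorem 1(b)

Locally $B=B(z)\in C^\alpha$, and $q=\sqrt{2(B(z)-p)/(1+w^2)}$. By (2) there is an $\mathbb R^2$-valued $\Phi\in C^{1,\alpha}$ with
$$\Phi_x=(p,w),\qquad \Phi_z=(-qw,v)=F(B(z),\Phi_x).$$
Here $F$ is smooth, and its derivative in $(p,w)$ is
$$J=\frac1n\begin{pmatrix}vw&-q\\v^3&vw\end{pmatrix}.$$
The eigenvalues $(vw\pm iv)/n$ of $J$ are not real.

The difference quotients $\Phi^h=\delta\Phi/h$ are uniformly bounded and solve $\Phi^h_z=J_h\Phi^h_x$. The matrices $J_h$ are bounded in $C^\alpha$ and converge locally uniformly to $J$. So these first-order systems are uniformly elliptic for small $h$. The interior Schauder estimate for elliptic systems [5] bounds the local $C^{1,\alpha}$ norm of $\Phi^h$ by its supremum norm, uniformly in $h$.

Thus $(p,w)\in C^{1,\alpha}_{\rm loc}$ and $(p,w)_z=J(p,w)_x$. This says that (9) holds with equality at each point. We have
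$$\partial_x=v\,u\cdot\nabla,\qquad Z=\frac{v^2}{n}\,u^\perp\cdot\nabla,\qquad dw=n\,d\theta .$$
The two equations therefore read
$$u\cdot\nabla p=|u|^2\,u^\perp\cdot\nabla\theta,\qquad u^\perp\cdot\nabla p=-|u|^2\,u\cdot\nabla\theta .$$
That is, $\nabla p=-|u|^2\nabla^\perp\theta$.

For the Liouville statement we use the pressure, as in [10]. Under (1), the equation $\operatorname{div}(|u|^{-2}\nabla p)=0$ is uniformly elliptic in $\mathbb R^2$. Let $p_\rho$ be the mean of $p$ on the disc $\mathbb D_\rho$. Since $\nabla p=-\operatorname{div}(u\otimes u)$, Nečas's inequality gives
$$\|p-p_\rho\|_{L^2(\mathbb D_\rho)}\le C\|u\otimes u\|_{L^2(\mathbb D_\rho)}\le C\rho .$$
The De Giorgi–Nash estimate [8, Theorem 8.24] then gives $[p]_{C^\epsilon(\mathbb D_{\rho/2})}\le C\rho^{-\epsilon}$ for some $\epsilon>0$. So $p$ is constant, and hence so is $\theta$. As $\operatorname{div}u=0$, the flow is a shear flow. ∎

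## 3. Flexibility

We use a Nash iteration in the spirit of [4]. Notation is independent of Section 2.

### 3.1. Setting

As in [17], we write the stress as the cofactor matrix of a Hessian. Since
$$u\otimes u+pI=\operatorname{cof}(\nabla\psi\otimes\nabla\psi+pI),$$
the Euler equations on a simply connected set amount to
$$\nabla^2\varphi=\nabla\psi\otimes\nabla\psi+pI .$$
Let $\bar\psi,\bar\varphi$ be the potentials of $\bar u$. Put $\bar W=(\nabla\bar\psi,\nabla^2\bar\varphi)$ and $K=\overline\Omega$.

**A phase function.** We need a polynomial $\Xi$ whose gradient $\xi$ satisfies
$$\nabla\bar\psi\cdot\xi>0,\qquad \nabla\bar\psi\cdot\xi^\perp=\bar u\cdot\xi>0\qquad\text{on }K.\tag{11}$$
In the periodic case, rotate and normalize so that $\bar\psi=x_1+x_2$, and take $\Xi=x_1$.

In the compact case $\bar u$ has no closed orbit, since one would enclose a zero. By Poincaré–Bendixson, the forward orbit of each $y\in K$ leaves $K$. Take a thin flow box around an arc that starts just before $y$ and ends outside $K$. It supports a smooth function $\vartheta_y$ with $\bar u\cdot\nabla\vartheta_y\ge0$ on $K$ and strict inequality at $y$: let $\vartheta_y$ decrease along the flow only near the far end. A finite sum $\vartheta$ of such functions has $\bar u\cdot\nabla\vartheta>0$ on $K$. For $k$ large, a polynomial $C^1$-close to $\vartheta+k\bar\psi$ satisfies (11).

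**Two defects.** Let $W=(g,H)$ consist of a vector and a symmetric matrix. Set $\omega=\xi\cdot\xi$ and
$$g_1=g\cdot\xi,\quad g_2=g\cdot\xi^\perp,\quad H_{11}=\xi\cdot H\xi,\quad H_{12}=\xi\cdot H\xi^\perp,\quad H_{22}=\xi^\perp\cdot H\xi^\perp .$$
Dot products are extended bilinearly to complex vectors. Define rational functions of $(x,W)$ by
$$\Theta=\frac{g_1}{g_2}-\frac{g_2}{g_1},\qquad R=\frac{H_{12}}{g_1g_2}-1,\qquad S=H_{22}-H_{11}+H_{12}\Theta .$$
At real points, $R=S=0$ means that $H-g\otimes g$ is a multiple of $I$. The function $S$ is linear in $H$.

The renormalization symmetry takes the following form. For scalars $s\neq0$ and $s'$, the substitution $(g,H)\mapsto(sg,\,H+s'g\otimes g)$ acts by
$$\Theta\mapsto\Theta,\qquad S\mapsto S,\qquad 1+R\mapsto\frac{1+R+s'}{s^2}.\tag{12}$$

Fix a smooth $\chi$ with $S(x,\nabla\bar\psi,\nabla^2\chi)\ge1$ on $K$. In the periodic case take $\chi=-x_1^2/2$. Otherwise a large multiple of $-e^{k\Xi}$, with $k$ large, works because $S(x,g,\xi\otimes\xi)=-\omega^2$. Put
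$$M=2+\sup_KS(x,\nabla\bar\psi,\nabla^2\chi),\qquad \mathcal D=\{\zeta\in\mathbb C:\ \operatorname{Re}\zeta>\tfrac12,\ |\zeta|<M\}.$$
We also need the coefficients
$$\gamma_1=\omega\Big(\frac1{g_2}+\frac{g_2}{g_1^2}\Big),\qquad \gamma_2=\frac{\omega^2H_{12}\,g_2}{2g_1^3}.$$

Let $\mathcal N_d$ be the complex $d$-neighborhood of $\{(y,\bar W(y)):y\in K\}$. By (11) and $\bar H_{12}=\bar g_1\bar g_2$, we can fix $d>0$ such that on $\mathcal N_{2d}$:

- $g_1,g_2,\gamma_1,\gamma_2,\omega$ are bounded, with real parts bounded below by a positive constant;
- $\Theta,R,S$ are holomorphic, with bounded derivatives up to order three.

From now on, constants depend only on these fixed data. Let $K_\rho=\{x\in\mathbb C^2:\operatorname{dist}(x,K)<\rho\}$.

**Definition.** Let $a,\lambda\ge1$, and set $\eta=e^{-a}$, $r=a\eta$. An *$(a,\lambda)$-subsolution* is a pair $\psi,\varphi$ of holomorphic functions on $K_{1/\lambda}$, real at real points, such that $W=(\nabla\psi,\nabla^2\varphi)$ has graph in $\mathcal N_{2d}$ and
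$$R(x,W)/r\in\mathcal D,\qquad S(x,W)/\eta^2\in\mathcal D\qquad\text{on }K_{1/\lambda}.$$
In the periodic case we also require $\psi-\bar\psi$ and $\nabla^2\varphi$ to be $2\pi$-periodic in both variables.

### 3.2. One stage

**Proposition 6.** *There are constants $a_*,C$ with the following property. Let $a\ge a_*$ and $\frac32a\le a_+\le3a$. Let $W$ come from an $(a,\lambda)$-subsolution with graph in $\mathcal N_d$. Put*
$$\eta_+=e^{-a_+},\qquad r_+=a_+\eta_+,\qquad \mu=\lceil a^7\lambda\rceil,\qquad \lambda_+=a^9\lambda\,\eta^{1/2}\eta_+^{-2}.$$
*Then there is an $(a_+,\lambda_+)$-subsolution with*
$$|W_+-W|\le Cr^{1/2}\quad\text{on }K_{1/\lambda_+}.\tag{13}$$
*Moreover, on $K$, for some function $k$ with $C^{-1}\le k\le C$,*
$$\Theta_+-\Theta=\eta\big(k\cos(\mu\Xi)+O(1/a)\big),\qquad |\nabla(\Theta_+-\Theta)|\le C\eta_+^2\lambda_+ .\tag{14}$$

Here $\Theta=\Theta(x,W(x))$ and $\Theta_+=\Theta(x,W_+(x))$. We use the same convention for $R,S$ and for primes.

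*Proof.* **Step 1: an oblique wave reduces $S$.** We seek
$$\psi'=\psi+\frac\eta\mu A(x)\sin(\mu\Xi),\qquad \varphi'=\varphi+\frac\eta{\mu^2}Q(x,\mu\Xi).$$
Here $Q(x,t)$ is $2\pi$-periodic in $t$, and its mean $\langle Q\rangle$ in $t$ is zero. Writing $Y=(A,Q)$, we have $W'=W+\eta V(Y)|_{t=\mu\Xi}$, where
$$V^0(Y)=\big(A\cos t\ \xi,\ \ Q_{tt}\,\xi\otimes\xi\big),$$
$$V(Y)=V^0(Y)+\Big(\frac{\sin t\,\nabla A}{\mu},\ \ \frac{\xi\otimes\nabla Q_t+\nabla Q_t\otimes\xi+Q_t\nabla\xi}{\mu}+\frac{\nabla^2Q}{\mu^2}\Big).$$
Both are linear in $Y$ and have zero mean in $t$.

We find $Y$ by successively absorbing errors, as Källén does [13]. The estimates use slowly shrinking complex domains, as in Neishtadt's averaging method [15]. Let
$$U_s=K_{s/\lambda}\times\{|\operatorname{Im}t|<s\},\qquad N=\lceil9a\rceil .$$
For $0\le i\le N+1$, let $\|\cdot\|_i$ be the supremum norm on $U_{1-i/(4N)}$. Cauchy's estimates give
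$$\|V^0(Y)\|_{i+1}\lesssim a^2\|Y\|_i,\qquad \|V(Y)-V^0(Y)\|_{i+1}\lesssim a^{-5}\|Y\|_i .\tag{15}$$

Expand
$$S(x,W+\eta V)=S+\eta S_1[V]+\eta^2S_2[V,V]+\eta^3S_3(V).$$
The linear form $S_1$ and the quadratic form $S_2$ are bounded and independent of $t$. While $\eta|V|<d$, the remainder satisfies $|S_3|\lesssim|V|^3$ and $|\partial_VS_3|\lesssim|V|^2$.

The vector $V^0$ changes only $g_1$ and $H_{11}$, by $\omega A\cos t$ and $\omega^2Q_{tt}$ respectively. Hence
$$S_1[V^0]=-\omega^2Q_{tt}+\gamma_1H_{12}A\cos t,\qquad \langle S_2[V^0,V^0]\rangle=-\gamma_2A^2 .$$
With $f=(S-\eta_+^2)/\eta^2$, we obtain the identity
$$S(x,W+\eta V)-\eta_+^2=\eta^2\big(f-\gamma_2A^2+\mathcal E_0\big)+\eta\big(-\omega^2Q_{tt}+\gamma_1H_{12}A\cos t+\mathcal E_1\big),\tag{16}$$
where
$$\mathcal E_0=\big\langle S_2[V,V]-S_2[V^0,V^0]+\eta S_3(V)\big\rangle,$$
$$\mathcal E_1=S_1[V-V^0]+(\mathrm{Id}-\langle\cdot\rangle)\big(\eta S_2[V,V]+\eta^2S_3(V)\big).$$
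Note that $\langle\mathcal E_1\rangle=0$. Put $\mathcal E=(\mathcal E_0,\mathcal E_1)$. If $\|Y\|_i$ and $\|\tilde Y\|_i$ are bounded by a fixed constant and $a$ is large, (15) gives
$$\|\mathcal E(Y)\|_{i+1}\lesssim a^{-3},\qquad \|\mathcal E(Y)-\mathcal E(\tilde Y)\|_{i+1}\lesssim a^{-3}\|Y-\tilde Y\|_i .\tag{17}$$

For large $a$ we have $\operatorname{Re}f\ge2/5$ and $|f|\le M+1$. Given $e=(e_0(x),e_1(x,t))$ with $\|e\|_i\le1/4$ and $\langle e_1\rangle=0$, define $\mathcal Y(e)=(A,Q)$ by
$$A=\frac{\sqrt{f+e_0}}{\sqrt{\gamma_2}},\qquad Q=\omega^{-2}\,\partial_t^{-2}\big(\gamma_1H_{12}A\cos t+e_1\big).$$
We use principal square roots and mean-zero periodic primitives. The map $\mathcal Y$ is bounded and Lipschitz in each norm $\|\cdot\|_i$, with uniform constants.

Set $Y_0=\mathcal Y(0)$ and $Y_{i+1}=\mathcal Y(\mathcal E(Y_i))$. By (17) these are well defined for $i\le N$, with
$$\|Y_i\|_i\le C,\qquad \|Y_i-Y_{i-1}\|_i\le(Ca^{-3})^i .$$
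Choose $Y=Y_N$. The two brackets in (16) are then the components of $\mathcal E(Y_N)-\mathcal E(Y_{N-1})$. So for large $a$, the left side of (16) has modulus at most $e^{-N}\le\eta_+^3$ on $U_{1/2}$.

Since $Y_N$ is bounded on $U_{3/4}$, we also have $|V|\lesssim1$ and $|V-V^0|\lesssim a^{-7}$ on $U_{1/2}$. Because $\Xi$ is real on $K$, there is a constant $c>0$ such that $(x,\mu\Xi(x))\in U_{1/2}$ for $x\in K_{2c/\mu}$. On $K_{2c/\mu}$ we conclude that
$$|W'-W|\lesssim\eta,\qquad |S'-\eta_+^2|\le\eta_+^3,\qquad \Theta'-\Theta=\eta\big(\gamma_1A\cos(\mu\Xi)+O(a^{-7})\big).\tag{18}$$
On $K$, the function $k=\gamma_1A$ is real and lies between two positive constants.

**Step 2: renormalization reduces $R$.** By (18), $R'=R+O(r/a)$. Also $r_+/r\le3\eta^{1/2}$. So $\operatorname{Re}(R'-r_+)\ge r/4$, and
$$m=\sqrt{\frac{2(R'-r_+)}{1+r_+}}$$
is holomorphic on $K_{2c/\mu}$. It satisfies $(1+r_+)(1+m^2/2)=1+R'$. On $K_{c/\mu}$, Cauchy's estimates give
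$$|\nabla^jm|\lesssim r^{1/2}\mu^j\quad(j=0,1,2),\qquad |\nabla^2\psi'|\lesssim\mu .$$

Put $\nu=\lceil\lambda_+/a\rceil$ and
$$\psi_+=\psi'+\frac m\nu\sin(\nu\psi'),\qquad \varphi_+=\varphi'-\frac{1+r_+}{\nu^2}\Big(2m\cos(\nu\psi')+\frac{m^2}8\cos(2\nu\psi')\Big).$$
For large $a$ we have $\nu\ge\mu$ and $K_{1/\lambda_+}\subset K_{c/\mu}$. On $K_{1/\lambda_+}$ we have $|\operatorname{Im}(\nu\psi')|\lesssim\nu/\lambda_+\le1$, so the trigonometric factors are bounded. Differentiating, with $W'=(g',H')$, gives
$$W_+=(sg',\ H'+s'g'\otimes g')+O(r^{1/2}\mu/\nu),$$
where
$$s=1+m\cos(\nu\psi'),\qquad s'=(1+r_+)\Big(2m\cos(\nu\psi')+\frac{m^2}2\cos(2\nu\psi')\Big).$$
By the choice of $m$, we have $1+R'+s'=(1+r_+)s^2$. By the choice of $\lambda_+$, we have $r^{1/2}\mu/\nu\le2a^{-1/2}\eta_+^2$. Therefore (12) gives, on $K_{1/\lambda_+}$,
$$|R_+-r_+|+|S_+-S'|+|\Theta_+-\Theta'|\lesssim a^{-1/2}\eta_+^2 .\tag{19}$$

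Estimate (13) follows from (18) and $|m|\lesssim r^{1/2}$. In particular the new graph lies in $\mathcal N_{2d}$. By (18) and (19), the ratios $R_+/r_+$ and $S_+/\eta_+^2$ are close to $1$, so they lie in $\mathcal D$. All operations preserve reality. In the periodic case they preserve periodicity, since $\mu$ and $\nu$ are integers. Thus we have an $(a_+,\lambda_+)$-subsolution.

The first part of (14) follows from (18) and (19). Cauchy's estimates, applied separately to $\Theta'-\Theta$ and $\Theta_+-\Theta'$, bound the gradient in (14) by $C(\eta\mu+\eta_+^2\lambda_+)\lesssim\eta_+^2\lambda_+$. ∎

### 3.3. Proof of Theorem 2

Let $b=1+\sqrt3/2$. For a large $L$, put
$$a_j=L\big(2b^j-(3/2)^j\big),\qquad \eta_j=e^{-a_j},\qquad r_j=a_j\eta_j .$$
Then $a_0=L$ and $\frac32a_j\le a_{j+1}\le3a_j$. The lower-order term in $a_j$ is what allows us to reach the endpoint.

**The first subsolution.** The pair $\bar\psi$, $(1+r_0)\bar\varphi+\eta_0^2\chi$ has
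$$R=r_0+O(\eta_0^2),\qquad S=\eta_0^2\,S(x,\nabla\bar\psi,\nabla^2\chi).$$
For large $L$, the ratios $R/r_0$ and $S/\eta_0^2$ therefore lie in a compact subset of $\mathcal D$ on $K$. In the periodic case this pair is polynomial. Otherwise replace it by polynomials sufficiently close to it in $C^2$ on $K$.

By continuity, for some large $\lambda_0$ we obtain an $(a_0,\lambda_0)$-subsolution with graph in $\mathcal N_{d/2}$ and with $|W_0-\bar W|<\varepsilon/2$ on $K$.

We take $L$ so large that also $C\sum_jr_j^{1/2}<\frac12\min(d,\varepsilon)$. This is possible because $C$ does not depend on $\lambda_0$. By (13), the graphs then stay in $\mathcal N_d$, and Proposition 6 can be applied indefinitely.

The fields $W_j$ converge uniformly on $K$ to a limit $(g,H)$ with $R=S=0$. So $H=g\otimes g+pI$ for a continuous $p$. Put $u=-g^\perp$. Both $u$ and $\operatorname{cof}H=u\otimes u+pI$ are uniform limits of divergence-free fields, so $(u,p)$ solves the Euler equations. Moreover $\|u-\bar u\|_\infty<\varepsilon$, and $u\ne0$ because $g_1>0$.

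**Hölder regularity.** By (13) and Cauchy's estimate,
$$\|W_{j+1}-W_j\|_{C^{\alpha_*}(K)}\lesssim r_j^{1/2}\lambda_{j+1}^{\alpha_*}.$$
The frequencies satisfy
$$\log\lambda_{j+1}=\log\lambda_0+\sum_{i=0}^j\big(2a_{i+1}-\tfrac12a_i+9\log a_i\big).$$
We have
$$\frac{2b-\frac12}{b-1}=2+\sqrt3=2b,\qquad (2+\sqrt3)^2=\frac1{\alpha_*}.$$
Summing the two geometric series therefore gives
$$\sum_{i=0}^j\big(2a_{i+1}-\tfrac12a_i\big)=L\Big(\frac{b^j}{\alpha_*}-\frac{15}2\Big(\frac32\Big)^j+1-2\sqrt3\Big).$$
Since $\log r_j^{1/2}=-Lb^j+\frac L2(3/2)^j+\frac12\log a_j$, the terms in $b^j$ cancel:
$$\log\big(r_j^{1/2}\lambda_{j+1}^{\alpha_*}\big)\le-\frac{15\alpha_*-1}{2}\,L\Big(\frac32\Big)^j+C_{L,\lambda_0}(j+1)^2 .$$
Now $1/\alpha_*=7+4\sqrt3<15$. Hence $\sum_j r_j^{1/2}\lambda_{j+1}^{\alpha_*}<\infty$, and $u,p\in C^{\alpha_*}(K)$.

**Failure of Bernoulli's law.** Suppose that the law holds in some disc in $\Omega$. By Theorem 1(b), $u/|u|$ is $C^1$ there. Since $\Theta$ is homogeneous of degree zero in $g$, the function $\Theta_\infty=\lim\Theta_j$ is Lipschitz on a smaller disc.

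On the other hand, $\eta_{j+1}^2\lambda_{j+1}\ge2\eta_j^2\lambda_j$. So (14) gives, with $C'$ independent of $j$,
$$|\nabla\Theta_j|\le C'\eta_j^2\lambda_j,\qquad |\Theta_\infty-\Theta_{j+1}|\lesssim\eta_{j+1}.$$
Since $\xi\ne0$, for large $j$ the smaller disc contains points $y,y'$ with $|y-y'|\lesssim1/\mu_j$ at which $\cos(\mu_j\Xi)$ equals $1$ and $-1$ respectively. By (14),
$$\Theta_\infty(y)-\Theta_\infty(y')\ge\big(2C^{-1}-o(1)\big)\,\eta_j .$$
But $\eta_j\mu_j\ge\eta_j^2\lambda_j\to\infty$, which contradicts the Lipschitz bound. ∎
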